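\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\sM}{\mathsf M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Unramified branching law for orthogonal groups]{The branching law for unramified representations of split orthogonal groups}
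\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which irreducible unramified representations of a split $p$-adic group $\SO_{n+1}\times\SO_n$, $p$ odd, have a non-zero $\SO_n$-invariant functional, and do the same for Bessel functionals of any corank. The answer is a set of inequalities between the multiplicities of the Satake parameters. For unramified representations of Arthur type it is the one conjectured by Gan, Gross and Prasad. The proof applies the Casselman--Shalika method, in the form due to Hironaka and Sakellaridis, at the parameters where the principal series is reducible.
\end{abstract}

\subjclass[2020]{Primary 22E50; Secondary 11F70, 20C08}

\maketitle

\section{Introduction}

Let $F$ be a $p$-adic field with $p$ odd, and let $W\subset V$ be split quadratic spaces over $F$ with $\dim V=\dim W+1$. Put
\[ G=\SO(V)\times\SO(W), \]
and let $H$ be the diagonal copy of $\SO(W)$. An irreducible smooth representation $\pi$ of $G$ is called \emph{distinguished} if $\Hom_H(\pi,\C)\neq0$. When $W$ has larger odd codimension, one makes the same definition with the Bessel subgroup and its character.

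For generic $L$-packets, the distinguished representations were predicted by Gross and Prasad and determined by Waldspurger and M{\oe}glin--Waldspurger (\cite{GGP1}, \cite{MW}). Gan, Gross and Prasad later proposed an answer for the non-tempered $L$-packets attached to Arthur parameters (\cite[\S6]{GGP2}): such a packet should have a distinguished member exactly when its two parameters form a \emph{relevant pair}. The analogous conjecture for general linear groups is a theorem of Chan (\cite{Ch}), one direction being due to M.~Gurevich (\cite{Gu}). For classical groups, the results known to me concern small rank or special families of parameters; see \cite{GGP2}, \cite{GS} and, for Fourier--Jacobi periods, \cite{Ha}. The work on restriction of unramified representations in the tradition of \cite{V} concerns the $L^2$ decomposition, which is a different question.

Here we treat the unramified representations, which are the ones that occur at almost every place of an automorphic representation. We decide for each of them, unitary or not, whether it is distinguished. For those of Arthur type this proves the prediction of \cite{GGP2}, in both directions and in every rank. I know of no earlier proof. The statement appears in section \ref{secprelim}.

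Kato, Murase and Sugano (\cite{KMS}) showed that for \emph{every} Satake parameter there is exactly one normalized spherical Hecke eigenfunction on $G/H$, and they computed it. This does not answer our question. The irreducible representation is distinguished only when that function generates an irreducible module, and this cannot be seen from the action of the spherical Hecke algebra.

We therefore pass to Iwahori invariants, following the variant of the method of \cite{C} and \cite{CS} that was introduced by Hironaka (\cite{H}) and developed by Sakellaridis for the Shalika model (\cite{S1}). One projects the invariant functional to Iwahori level, where the dominant translates of one Iwahori orbit stay in the open Borel orbit. The functional is then described by a single Laurent polynomial. In \cite{S1} this is done for characters in general position, in order to obtain a formula. We do it at an arbitrary parameter, and ask whether the polynomial is divisible by the one in Macdonald's formula, in a suitable finite-dimensional algebra.

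Two further steps are needed. First, the open orbit does not generate all Iwahori invariants. We show that it is enough to add a few neighbouring orbits, whose polynomials are obtained by deleting factors. The induction used for this rests on the familiar orbit analysis of \cite[\S15]{GGP1} and \cite{MW}. Second, we prove divisibility by reading the polynomials as Euler classes on flag varieties of the dual group. That point of view comes from Kazhdan and Lusztig (\cite{KL}) and from Reeder's work on Whittaker functions (\cite{R}). The moment map in our criterion is the one in Yun's reformulation of relevance (\cite[\S4]{GGP2}) and in \cite{BZSV}.

The paper is organized as follows. Section \ref{secprelim} fixes notation and states the results. Section \ref{secopen} describes the open orbit and its neighbours. Section \ref{seciwahori} reviews the method and formulates a divisibility condition, and section \ref{secvanishing} shows that this condition is equivalent to distinction. We derive the inequalities from it in section \ref{secnec}, and prove the converse in section \ref{secgeom}. Section \ref{secarthur} treats Arthur parameters and Bessel models, and section \ref{secgeneral} discusses the scope of the argument.

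\section{Preliminaries and statement of the result}\label{secprelim}

Let $\oo$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q$ the order of the residue field. Put $\kappa=q^{-1/2}$. We write $V=W\oplus Fe$ and $r=\dim W$, and we assume given self-dual lattices $\Lambda_V=\Lambda_W\oplus\oo e$. Their stabilizer is a hyperspecial subgroup $K\subset G$, and ``unramified'' refers to this $K$.

The dual group is $\check G=\SO(E_0)\times\Sp(E_1)$. The orthogonal space $E_0$ belongs to whichever of $V,W$ has even dimension, and the symplectic space $E_1$ to the other. For semisimple $s\in\check G$, let $\pi(s)$ be the irreducible unramified representation with Satake parameter $s$. Let $E_i(z)$ be the $z$-eigenspace of $s$ in $E_i$, and put
\[ m_i(z)=\dim E_i(z)=m_i(z^{-1}). \]
The representation $\sM=\Hom(E_0,E_1)$ has the moment map
\[ \mu:\sM\to\fg=\operatorname{Lie}\check G,\qquad \mu(\phi)=(\phi^*\phi,\phi\phi^*), \]
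where $\phi^*$ is the adjoint. It sends the $q^{1/2}$-eigenspace $\sM(s)$ of $s$ into the $q$-eigenspace $\fg(s)$.

\begin{theorem}\label{thm}
For semisimple $s\in\check G$, the following are equivalent.
\begin{enumerate}[(a)]
\item $\pi(s)$ is distinguished.
\item The map $\mu:\sM(s)\to\fg(s)$ has dense image.
\item For $\{i,j\}=\{0,1\}$ and all $z\in\C^\times$,
\begin{equation}\label{ineq}
m_j(z)\ \ge\ \min\{m_i(q^{1/2}z),\,m_i(q^{-1/2}z)\},
\end{equation}
except that for $i=0$ and $z=\pm1$ the right side is lowered by $1$.
\end{enumerate}
The same holds for the Bessel model of a split pair of any odd codimension.
\end{theorem}

For example, let $\dim W=2n\ge4$ and take the trivial representation of $\SO(W)$. Then (c) says that the eigenvalues on $E_1$ are $q^{\pm1/2},\dots,q^{\pm(n-3/2)}$ and a pair $x^{\pm1}$, where $x$ is arbitrary except that $x\neq-q^{\pm1/2}$.

An unramified Arthur parameter is a decomposition $E_i=\bigoplus_{a\ge1}\rho_{i,a}\otimes[a]$, compatible with the forms. Here $\rho_{i,a}$ is a unitary unramified representation of the Weil group, and $[a]$ is the $a$-dimensional irreducible representation of $\operatorname{SL}_2(\C)$. Its Satake parameter $s$ is the image of $(\operatorname{Frob},\operatorname{diag}(q^{1/2},q^{-1/2}))$. The pair is \emph{relevant} (\cite[\S3]{GGP2}) if there are decompositions $\rho_{i,a}=\rho_{i,a}^+\oplus\rho_{i,a}^-$ with $\rho_{j,a}^+\simeq\rho_{i,a+1}^-$ for $\{i,j\}=\{0,1\}$ and all $a\ge1$.

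\begin{corollary}\label{cor}
The unramified representation attached to an unramified Arthur parameter is distinguished if and only if the pair is relevant.
\end{corollary}

The codimension is one until section \ref{secarthur}, and we use the following notation. Fix a Borel subgroup $B=AN$ over $\oo$, with modular character $\delta$ and Iwahori subgroup $I\supset B(\oo)$. Put $A_0=A(\oo)$. Number the standard cocharacters of $A$ alternately: $\ep_1,\ep_3,\dots$ act on the successive lines of the isotropic flag in $V$, and $\ep_2,\ep_4,\dots$ on those in $W$. The last one is $\ep_r$. They are characters of the dual torus $\check A$. The positive roots of $\check G$ are the $\ep_k\pm\ep_l$ with $k<l$ and $l-k$ even, and the $2\ep_k$ with $r-k$ odd. The weights of $\sM$ are $\pm\Theta$, where
\[ \Theta=\{\ep_k\pm\ep_l:\ k<l,\ l-k\text{ odd}\}. \]
Let $\cW$ be the Weyl group, $R=\C[\check A]$ and $Z=R^{\cW}$. Define $\cA:R\to Z$ and two elements of $R$ by
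\[ \cA(p)=\sum_{w\in\cW}w\Big(\frac{p}{\prod_{\alpha>0}(1-e^{-\alpha})}\Big), \]
\[ b_0=\prod_{\alpha>0}(1-q^{-1}e^{-\alpha}),\qquad b=\prod_{\theta\in\Theta}(1-\kappa e^{-\theta}). \]

We write $\cS(X)$ for the locally constant functions of compact support on $X$. A subscript such as $\Pi_N$ denotes the normalized Jacquet module. The ring $R$ acts on $\Pi_N^{A_0}$, with $e^\lambda$ acting as $\varpi^\lambda$.

\section{The open orbit and its neighbours}\label{secopen}

Let $X=X_r$ be the set of isometric embeddings $j:W\to V$, with the action $(g_1,g_2)j=g_1jg_2^{-1}$. Each $j$ extends to a unique element of $\SO(V)$, so $X=G/H$. Let $e_j$ be the image of $e$ under that element.

Let $v\in V$ and $w\in W$ span the first lines of our flags. Let $P_1\subset\SO(V)$ and $P_2\subset\SO(W)$ be the stabilizers of these lines, with unipotent radicals $U_1,U_2$. Put $V'=v^\perp/Fv$ and $W'=w^\perp/Fw$. Then $(W,V')$ and $(V',W')$ are pairs of the same kind as $(V,W)$. We denote their spaces of embeddings by $X_{r-1}$ and $X_{r-2}$, and keep the names $\ep_k$ for their cocharacters. Consider the functions
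\[ y_1(j)=(v,e_j),\qquad y_2(j)=(v,jw). \]
The element $\ep_1(a)\ep_2(a')$ multiplies $y_1$ by $a^{-1}$ and $y_2$ by $(aa')^{-1}$.

\begin{lemma}\label{orbits}
\begin{enumerate}[(i)]
\item $U_1$ acts freely on $X^1=\{y_1\neq0\}$, with quotient $F^\times\times X_{r-1}$. The first coordinate is $y_1$.
\item For $r\ge2$, $U_1\times U_2$ acts freely on $X^2=\{y_2\ne0\}$, with quotient $F\times F^\times\times X_{r-2}$. The first two coordinates are $y_1,y_2$.
\item Let $Y=\{y_1=0\}$. Then $U_1\backslash Y$ fibres over the set of isotropic lines of $W$, and the unipotent radical of the stabilizer of a line acts trivially on the fibre. The subset $Y\cap X^2$ is the preimage of the lines not orthogonal to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an isotropic $v^*$ with $(v,v^*)=1$, and identify $V'$ with $\langle v,v^*\rangle^\perp$. The group $U_1$ acts simply transitively on the vectors of given norm and given non-zero product with $v$.

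(i) Each orbit has exactly one point with $e_j\in\langle v,v^*\rangle$. For that point, $y_1$ determines $e_j$, we have $j(W)\supset V'$, and $j$ is determined by $y_1$ and the embedding $j^{-1}|_{V'}:V'\to W$, which is arbitrary.

(ii) Each $U_1$-orbit has exactly one point with $jw=y_2v^*$. This point induces an embedding $\bar j:W'\to(v^*)^\perp/Fv^*=V'$. The points with given $y_2$ and $\bar j$ form a torsor under the unipotent radical of the stabilizer of $Fv^*$, which is isomorphic to $V'$. On this torsor $U_2$ acts through the subgroup $\bar j(W')$. The quotient is a line, on which $y_1$ is an affine coordinate.

(iii) The condition $y_1=0$ means $v\in j(W)$. The $U_1$-orbit of such a $j$ is determined by $w_j=j^{-1}v$ and the induced embedding $w_j^\perp/Fw_j\to V'$. The unipotent radical of the stabilizer of $Fw_j$ changes neither. Finally, $y_2(j)=(w_j,w)$.
\end{proof}

By (i) and induction, $B$ acts simply transitively on the points of a Zariski open subset $X^\circ$. The proof works over $\oo$ as well. In particular the submodule $\cS(X^\circ)_N^{A_0}$ of $\cS(X)_N^{A_0}$ is free of rank one over $R$.

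Integration along the orbits in (i) and (ii) gives inclusions
\begin{equation}\label{incl}
\begin{aligned}
\cS(F^\times)\otimes\cS(X_{r-1})&\subset\cS(X)_{U_1},\\
\cS(F)\otimes\cS(F^\times)\otimes\cS(X_{r-2})&\subset\cS(X)_{U_1U_2}.
\end{aligned}
\end{equation}
On the left sides, the Levi subgroup acts by translation times the square root of its modular character.

Call \emph{matching} a subset $S$ of
\[ \{\ep_k-\ep_{k+1}:1\le k<r\}\cup\{\ep_{r-1}+\ep_r\} \]
in which no index occurs twice. We attach to it an element $f_S\in\cS(X)_N^{A_0}$ by recursion, starting from $f_\emptyset=1$ for $r=0$. Using (\ref{incl}), put
\[ f_S=\begin{cases}1_{\oo^\times}\otimes f_S^{(r-1)}&\text{if the index $1$ does not occur in $S$},\\
1_{\oo}\otimes1_{\oo^\times}\otimes f^{(r-2)}_{S\setminus\{\ep_1-\ep_2\}}&\text{if $\ep_1-\ep_2\in S$},\end{cases} \]
where the superscript indicates the smaller space. There remains the case $r=2$, $S=\{\ep_1+\ep_2\}$. There we use the second formula, with $Fw$ replaced by the other isotropic line of $W$.

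\begin{lemma}\label{generator}
The element $\prod_{\theta\in S}(1-\kappa e^{-\theta})f_S$ generates $\cS(X^\circ)_N^{A_0}$ over $R$.
\end{lemma}

\begin{proof}
We use induction on $r$. The first case of the definition is immediate.

In the second, $X^\circ$ is the preimage of $F^\times\times F^\times\times X_{r-2}^\circ$, because that preimage is an open $B$-orbit. Let $\theta=\ep_1-\ep_2$. The element $\varpi^{-\theta}$ multiplies $y_1$ by $\varpi$ and fixes $y_2$. Since $\dim U_1=\dim U_2+1$, its modular character is $q$. Hence
\[ e^{-\theta}(1_\oo\otimes1_{\oo^\times})=q^{1/2}\,1_{\varpi\oo}\otimes1_{\oo^\times},\qquad (1-\kappa e^{-\theta})(1_\oo\otimes1_{\oo^\times})=1_{\oo^\times}\otimes1_{\oo^\times}, \]
and the claim follows. The remaining case is the same with $\ep_2$ replaced by $-\ep_2$.
\end{proof}

\section{Projection to Iwahori invariants}\label{seciwahori}

We recall some standard facts (\cite{Bo}, \cite{C}, \cite{HKP}). Let $\mathcal H$ be the Iwahori--Hecke algebra, and let $\mathbf e_I,\mathbf e_K$ be the idempotents of $I$ and $K$. There is an embedding $p\mapsto T_p$ of $R$ into $\mathcal H$, with $T_{e^\lambda}=\delta^{-1/2}(\varpi^\lambda)\mathbf e_I\varpi^\lambda\mathbf e_I$ for dominant $\lambda$. It maps $Z$ onto the centre, and $z\in Z$ acts on $\pi(s)^I$ by $z(s)$. We have
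\begin{equation}\label{mac}
\mathbf e_K\mathcal H=\mathbf e_KT_R,\qquad\mathcal H\mathbf e_K=T_R\mathbf e_K,\qquad \mathbf e_KT_p\mathbf e_K=c_0\,T_{\cA(pb_0)}\mathbf e_K
\end{equation}
with a constant $c_0\ne0$. The last identity is Macdonald's formula.

For every smooth $\Pi$, the map $\Pi^I\to\Pi_N^{A_0}$ is an isomorphism of $R$-modules. We use it to regard $f_S$ as an element of $\cS(X)^I$. The representations generated by their $I$-fixed vectors form a direct factor of the category, the \emph{Iwahori block}. Jacquet functors take it to the Iwahori blocks of the Levi subgroups.

Let $\xi\in X(\oo)$ be a point whose reduction lies in the open orbit. We pair functions on $X$ by an invariant measure. The following is the main theorem of \cite{KMS} in our notation; see also \cite{S2}.

\begin{theorem*}[Kato--Murase--Sugano]
Every $K$-orbit on $X$ contains a point $\varpi^\lambda\xi$ with $\lambda$ dominant. For every $s$, the $K$-invariant functions $\Omega$ on $X$ such that $\langle\Omega,T_zf\rangle=z(s)\langle\Omega,f\rangle$ for $z\in Z$, $f\in\cS(X)^K$ form a line. It is spanned by a function $\Omega_s$ with $\Omega_s(\xi)=1$, and for dominant $\lambda$
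\begin{equation}\label{kms}
\Omega_s(\varpi^\lambda\xi)=c_r^{-1}\,\delta^{1/2}(\varpi^\lambda)\,\cA(e^\lambda b)(s),
\end{equation}
where $c_r=\cA(b)$ is a non-zero constant.
\end{theorem*}

For a matching $S$, put
\[ b_S=b\Big/\prod_{\theta\in S}(1-\kappa e^{-\theta})\ \in R. \]
Let $f_0$ be the characteristic function of $X(\oo)$.

\begin{proposition}\label{classes}
There are units $u_0,u_S$ of $R$ such that, for all $s$ and all $p\in R$,
\[ \langle\Omega_s,T_pf_0\rangle=\cA(p\,u_0b_0)(s),\qquad\langle\Omega_s,T_pf_S\rangle=\cA(p\,u_Sb_S)(s). \]
\end{proposition}

\begin{proof}
The first formula follows from (\ref{mac}).

For $f\in\cS(X)^I$, the number $\langle\Omega_s,T_pf\rangle$ is a regular function of $s$, by (\ref{kms}). So it defines a $Z$-linear map $R\to Z$ in the variable $p$. Such a map is determined by its values on any $Z$-submodule of full rank. Examples of these are a non-zero ideal, and the $Z$-span of the dominant monomials, which is a subring with the same fraction field as $R$.

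Now comes the step taken from \cite{H} and \cite[\S\S5--6]{S1}. The orbit map $B\to X$ at $\xi$ is an open immersion over $\oo$, so $I\xi=B(\oo)\xi$. For dominant $\lambda$ we get
\[ \varpi^\lambda I\xi=\varpi^\lambda B(\oo)\xi\subset K\varpi^\lambda\xi. \]
By (\ref{kms}), $\langle\Omega_s,T_p1_{I\xi}\rangle$ is therefore a fixed non-zero multiple of $\cA(pb)(s)$ when $p$ is a dominant monomial, and hence for all $p$.

The function $1_{I\xi}$ generates $\cS(X^\circ)_N^{A_0}$. By Lemma \ref{generator}, it equals $\prod_{\theta\in S}(1-\kappa e^{-\theta})f_S$ up to a unit. This gives the second formula for $p$ in a non-zero ideal, and hence for all $p$.
\end{proof}

Let $Q_s$ be the quotient of $\cS(X)$ by the largest subrepresentation on which $\Omega_s$ vanishes. The space $Q_s^K$ is the line spanned by $f_0$, and every non-zero subrepresentation of $Q_s$ contains this line. So $Q_s$ lies in the Iwahori block, and $f_0$ generates in it an irreducible subrepresentation, which is $\pi(s)$.

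We claim that $\pi(s)$ is a quotient of $\cS(X)$ if and only if $Q_s=\pi(s)$. Indeed, compose a surjection $\cS(X)\to\pi(s)$ with the $K$-invariant functional on $\pi(s)$. By uniqueness the result is a non-zero multiple of $\Omega_s$, so the surjection has the same kernel as $\cS(X)\to Q_s$. The converse is clear.

Consider the ideal
\[ J_s=\{p\in R:\ \cA(pp')(s)=0\text{ for all }p'\in R\}. \]
By (\ref{mac}), the image in $Q_s$ of $f\in\cS(X)^I$ is determined by the functional $p\mapsto\langle\Omega_s,T_pf\rangle$, and $\pi(s)^I=T_Rf_0$. By Proposition \ref{classes}, the image of $f_S$ lies in $\pi(s)$ exactly when $b_S\in b_0R+J_s$. The rest of the paper studies the condition
\begin{equation}\label{goal}
b_S\in b_0R+J_s\quad\text{for every matching }S.
\end{equation}

\section{A vanishing result}\label{secvanishing}

\begin{proposition}\label{vanishing}
Let $C$ be a representation in the Iwahori block. A $G$-map $\cS(X)\to C$ which kills every $f_S$ is zero.
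\end{proposition}

\begin{proof}
We may assume that the map is surjective. It is enough to show that $C_{U_1}=0$, since then $C^I\simeq C_N^{A_0}=0$. We use induction on $r$, the case $r=0$ being trivial.

Consider the map $\cS(X_{r-1})\to C_{U_1}$ which sends $f$ to the image of $1_{\oo^\times}\otimes f$. Its target lies in the Iwahori block of the smaller group, and it kills all the generators $f_S^{(r-1)}$. So it is zero. The group $\ep_1(\oo^\times)$ acts trivially on $C_{U_1}$, and the translates of $1_{\oo^\times}$ span $\cS(F^\times)^{\oo^\times}$. Hence
\begin{equation}\label{kill1}
\cS(X^1)\text{ has image zero in }C_{U_1}.
\end{equation}
If $r=1$ then $X=X^1$, and we are done.

For $r\ge2$, apply the same argument to $f\mapsto1_\oo\otimes1_{\oo^\times}\otimes f$. The translates of $1_\oo\otimes1_{\oo^\times}$ under $\varpi^{\ep_1}$ and $\varpi^{\ep_2}$ span the unit-invariant functions in $\cS(F)\otimes\cS(F^\times)$. Hence
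\begin{equation}\label{kill2}
\cS(X^2)\text{ has image zero in }C_{U_1U_2}.
\end{equation}

Let $r=2$. Then $U_2$ is trivial, and (\ref{kill2}) holds for both isotropic lines of $W$. The two sets $X^2$ cover $X$, because $v$ is not orthogonal to $j(W)$. So $C_{U_1}=0$.

Let $r\ge3$. By (\ref{kill1}), $C_{U_1}$ is a quotient of $\cS(Y)_{U_1}$. The isotropic lines of $W$ now form one orbit. Lemma \ref{orbits}(iii) then shows that $\cS(Y)_{U_1}=\Ind_{\bar P_2}^{\SO(W)}\sigma$, where $\bar P_2$ is opposite to $P_2$ and $\sigma$ is a representation of the Levi subgroup. It also shows that the functions supported on the open cell give the subspace
\[ \sigma=\cS(Y\cap X^2)_{U_1U_2}\subset(\Ind_{\bar P_2}\sigma)_{U_2}. \]
Bernstein's second adjointness theorem (\cite{BK}, \cite[VI.9]{Re}) says that restriction to this subspace is a bijection
\[ \Hom_{\SO(W)}(\Ind_{\bar P_2}\sigma,C_{U_1})\to\Hom_{P_2/U_2}(\sigma,C_{U_1U_2}). \]
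Our surjection restricts to zero by (\ref{kill2}). So $C_{U_1}=0$.
\end{proof}

\begin{corollary}\label{criterion}
$\pi(s)$ is a quotient of $\cS(X)$ if and only if (\ref{goal}) holds.
\end{corollary}

\begin{proof}
Apply the proposition to $C=Q_s/\pi(s)$.
\end{proof}

By Frobenius reciprocity, $\pi(s)$ is a quotient of $\cS(X)$ exactly when its contragredient $\pi(s^{-1})$ is distinguished. Condition (c) is the same for $s$ and $s^{-1}$. To prove Theorem \ref{thm} in codimension one, it therefore suffices to show
\[ (\ref{goal})\ \Rightarrow\ \text{(c)}\ \Leftrightarrow\ \text{(b)}\ \Rightarrow\ (\ref{goal}). \]

\section{Dependence on one coordinate}\label{secnec}

We deduce (c) from (\ref{goal}) by testing against functions of one variable. The quotient of $L$-factors which appears is familiar from the work of Murase and Sugano (\cite{MS}).

Fix $i$, and let $j=1-i$. If $E_i=0$, or if $i=0$ and $\dim E_0=2$, the inequalities for this $i$ hold trivially. We exclude these cases. Let $k\in\{1,2\}$ be such that $\ep_k$ is a weight of $E_i$, and put $u=e^{\ep_k}$. Then $\cW$ permutes the weights of $E_i$ transitively. Let $\cW_k$ be the stabilizer of $\ep_k$, and let $\cA_k$ be the analogue of $\cA$ for $\cW_k$ and the roots not involving $\ep_k$. Put
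\[ D_i(x)=\det(1-xs\mid E_i)\in Z[x],\qquad\eta_1(u)=1,\qquad\eta_0(u)=1-u^{-2}. \]

Suppose that $\cA_k(p)=h(u)$, with $h$ a Laurent polynomial with coefficients in $Z$. Then
\begin{equation}\label{res}
\cA(p)(s)=\sum_{x\in\C^\times}\Res_{u=x}\ \frac{h(u)\,\eta_i(u)}{D_i(1/u)}\,\frac{du}{u},
\end{equation}
where the coefficients are evaluated at $s$. For $s$ in general position the residues are the terms of the sum over $\cW/\cW_k$, and both sides are regular in $s$.

We also have
\begin{equation}\label{inv}
\eta_i(u)\,R^{\cW_k}\subset Z[u^{\pm1}].
\end{equation}
Indeed, the invariants of all permutations and sign changes of the remaining coordinates of $E_i$ lie in $Z[u^{\pm1}]$. For $i=0$ one more generator is needed, the product of the $y-y^{-1}$ over the remaining coordinates $y$. Its product with $u-u^{-1}$ lies in $Z$.

\begin{lemma}\label{push}
The ideal generated by the $b_S$ contains an element $b'$ with $\cA_k(b')=c\,D_j(\kappa/u)$, where $c$ is a non-zero constant.
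\end{lemma}

\begin{proof}
Let $b^{(r-1)}$ and $b^{(r-2)}$ be the polynomials $b$ of $X_{r-1}$ and $X_{r-2}$. For $k=1$ take $b'=b=D_j(\kappa/u)\,b^{(r-1)}$. Then $c=c_{r-1}$.

For $k=2$ take
\[ b'=(1-\kappa e^{\ep_1-\ep_2})\,b_{\{\ep_1-\ep_2\}}=D_j(\kappa/u)\,D'(\kappa e^{-\ep_1})\,b^{(r-2)}, \]
where $D'$ is $D_i$ with the factors of $u^{\pm1}$ removed. Summing over the stabilizer of $\ep_1$ in $\cW_2$ replaces $b^{(r-2)}$ by $c_{r-2}$. As in (\ref{res}), the remaining sum applied to $D'(\kappa e^{-\ep_1})$ is the total residue on $\C^\times$ of $\Psi(t)\,dt/t$, where
\[ \Psi(t)=D'(\kappa/t)\,\eta_j(t)/D_j(1/t). \]
This total residue is $\Psi(\infty)-\Psi(0)$. We have $\Psi(\infty)=1$. Since $\dim E_j=\dim E_i$ for $j=1$ and $\dim E_j=\dim E_i+2$ for $j=0$, we have $\Psi(t)=O(t^2)$ at $0$. So $c=c_{r-2}$.
\end{proof}

\begin{proposition}
Condition (\ref{goal}) implies (c).
\end{proposition}

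\begin{proof}
Evaluate the coefficients of $D_i$ at $s$, and let $g_0\in\C[u]$ be the denominator of $D_i(q^{-1}/u)/D_i(1/u)$ in lowest terms. Put
\[ g=\eta_i(u)\,\eta_i(q^{1/2}u)\,g_0(u)\in R. \]
Write $b_0=b_0'b_0''$, where $b_0'$ is the product over the roots involving $\ep_k$. Then $b_0'$ is $\cW_k$-invariant, and in $R$ we have
\[ (1-q^{-1})\,\eta_i(q^{1/2}u)\,b_0'=D_i(q^{-1}/u). \]
By (\ref{inv}), for any $p\in R$ we obtain
\[ \cA_k(pgb_0)=g_0(u)\,D_i(q^{-1}/u)\,h(u)\quad\text{with }h\in Z[u^{\pm1}]. \]
The corresponding integrand in (\ref{res}) has no pole in $\C^\times$. Hence $gb_0\in J_s$.

By (\ref{goal}), $gb'\in J_s$ as well. Apply (\ref{res}) to $pgb'$ for all $p\in\C[u^{\pm1}]$. By Lemma \ref{push}, the function
\[ g(u)\,D_j(\kappa/u)\,\eta_i(u)/D_i(1/u) \]
has no pole in $\C^\times$.

Both sides of (\ref{ineq}) are unchanged by $z\mapsto z^{-1}$, so we may assume $|z|\le1$. Put $x=q^{-1/2}z$. Then $\eta_i(x)\neq0$, and comparing orders at $u=x$ gives
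\[ m_i(q^{-1/2}z)-m_j(z)\ \le\ \max\{0,\ m_i(q^{-1/2}z)-m_i(q^{1/2}z)\}+\operatorname{ord}_z\eta_i. \]
The last term is $1$ if $i=0$ and $z=\pm1$, and is $0$ otherwise. This is (c).
\end{proof}

\section{Geometric results}\label{secgeom}

\begin{lemma}\label{linear}
Conditions (b) and (c) are equivalent, whatever the dimensions of $E_0$ and $E_1$.
\end{lemma}

\begin{proof}
An element of $\sM(s)$ is an arbitrary family of maps $E_0(z)\to E_1(q^{1/2}z)$. Write $\fg(s)=\fg_0(s)\oplus\fg_1(s)$ according to the two factors. An element of $\fg_i(s)$ is a family of maps $E_i(q^{-1/2}z)\to E_i(q^{1/2}z)$, one for each pair $\{z,z^{-1}\}$. The map is arbitrary if $z\neq\pm1$. If $z=\pm1$ it amounts to a bilinear form on $E_i(q^{-1/2}z)$, alternating for $i=0$ and symmetric for $i=1$.

The corresponding component of $\mu(\phi)$ factors through $E_j(z)$. For fixed $i$, different pairs $\{z,z^{-1}\}$ involve disjoint sets of components of $\phi$.

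If $z\ne\pm1$, the component is the composite of two independent arbitrary maps. Such composites are dense exactly when (\ref{ineq}) holds. If $z=\pm1$, it is the pull-back of the form on $E_j(z)$ by an arbitrary map. Such pull-backs are dense exactly when $m_j(z)$ is at least the generic rank of a form of the given type. For $i=1$ that rank is $m_1(q^{-1/2}z)$. For $i=0$ it is the largest even number not exceeding $m_0(q^{-1/2}z)$, and $m_1(z)$ is even. So (c) says that both maps $\sM(s)\to\fg_i(s)$ have dense image.

This clearly follows from (b). Conversely, the centralizer of $s$ in the $i$-th factor has finitely many orbits on $\fg_i(s)$ (\cite{KL}), so it has a dense one. Under (c), a general $\phi$ maps into both dense orbits. By equivariance the image of $\mu$ contains their product.
\end{proof}

Take $s\in\check A$. For $t\in\cW s$, let $\check G_t$ be the connected centralizer of $t$, $\check B_t$ its Borel subgroup given by the positive roots, and $\cB_t=\check G_t/\check B_t$. Define a ring homomorphism
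\[ c_t:R\to H^*(\cB_t,\C),\qquad c_t(e^\lambda)=e^\lambda(t)\exp c_1(\mathcal L_\lambda), \]
where $\mathcal L_\lambda$ is the homogeneous line bundle of weight $\lambda$.

\begin{lemma}\label{local}
The maps $c_t$ induce an isomorphism $R/J_s\simeq\prod_{t\in\cW s}H^*(\cB_t,\C)$.
\end{lemma}

\begin{proof}
By Borel's presentation, $H^*(\cB_t,\C)$ is the coinvariant algebra of the Weyl group $\cW_t$ of $\check G_t$. So each $c_t$ is surjective, and by the Chinese remainder theorem so is their product.

Evaluate $\cA(p)$ near $s$, and group the terms according to the point $t\in\cW s$ and the coset of $\cW_t$. Each group has the form
\[ \sum_{w\in\cW_t}w\Big(\frac{p(te^y)\,d_t(y)}{\prod\alpha(y)}\Big), \]
where the product is over the positive roots of $\check G_t$, and $d_t$ is holomorphic with $d_t(0)\neq0$. Its value at $y=0$ is, up to sign, the integral over $\cB_t$ of the class of the numerator. It depends only on $t$. Hence
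\[ \cA(p)(s)=\sum_t\int_{\cB_t}c_t(p)\,d_t' \]
with invertible classes $d_t'$. Poincar\'e duality now identifies $J_s$ with the common kernel of the $c_t$.
\end{proof}

Let $\nu$ be a strictly dominant cocharacter of $\check A$ which is non-zero on every weight of $\sM$. Let $\sM^\nu$ be the sum of the weight spaces on which $\nu$ is positive, and put
\[ b^\nu=\prod_{\langle\theta,\nu\rangle>0}(1-\kappa e^{-\theta}), \]
the product being over weights of $\sM$. The space $\sM^\nu$ is stable under the Borel subgroup of $\check G$. It satisfies $\mu(\sM^\nu)\subset\fn$, where $\fn$ is the sum of the positive root spaces.

\begin{proposition}\label{euler}
If (b) holds, then $b^\nu\in b_0R+J_s$.
\end{proposition}

\begin{proof}
By Lemma \ref{local} we may work on one $\cB=\cB_t$. Condition (b) holds for $t$, which is conjugate to $s$. Put $\sM^\nu(t)=\sM^\nu\cap\sM(t)$ and $\fn(t)=\fn\cap\fg(t)$.

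The class $c_t(1-\kappa e^{-\theta})$ is a unit unless $e^{-\theta}(t)=q^{1/2}$, and in that case it is a unit times $c_1(\mathcal L_{-\theta})$. So, up to a unit, $c_t(b^\nu)$ is the Euler class $e_\sM$ of the homogeneous bundle with fibre $\sM(t)/\sM^\nu(t)$. In the same way, $c_t(b_0)$ is a unit times the Euler class $e_\fg$ of the bundle with fibre $\fg(t)/\fn(t)$. We must show that $e_\fg$ divides $e_\sM$.

The morphism
\[ \widetilde{\cB}=\check G_t\times^{\check B_t}\fn(t)\to\fg(t) \]
is projective with smooth source, so it is smooth over a dense open set $O$. By (b), there is $\phi\in\sM(t)$ with $n=\mu(\phi)\in O$. Let $\iota:\cB^n\to\cB$ be the inclusion of the fibre over $n$. This fibre is the zero locus of the section $n$ of our second bundle. Smoothness of the morphism means that the section is transversal, so $e_\fg=\iota_*1$.

The vector $\phi$ gives a section of the first bundle. Since $\mu(\sM^\nu)\subset\fn$, this section vanishes only at points of $\cB^n$. Therefore $e_\sM=\iota_*\gamma$ for some $\gamma\in H^*(\cB^n)$. If $\cB^n$ is empty, both classes are zero.

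We now use two theorems of Deligne (\cite[4.1.1, 4.2.6]{D}) on a smooth projective family over a smooth connected base. The monodromy representation on the cohomology of a fibre is semisimple, and every invariant class is the restriction of a class on any smooth compactification of the total space. Choose a compactification containing $\widetilde\cB$. Since $\widetilde\cB$ is a vector bundle over $\cB$, it follows that $\iota^*H^*(\cB)$ is exactly the space of monodromy invariants. By semisimplicity, the Poincar\'e pairing of $\cB^n$ is non-degenerate on that space.

Let $a\in H^*(\cB)$ satisfy $ae_\fg=0$. Then $\iota^*a$ is orthogonal to $\iota^*H^*(\cB)$, so $\iota^*a=0$. Hence $ae_\sM=\iota_*(\iota^*a\cdot\gamma)=0$. Thus the annihilator of $e_\fg$ kills $e_\sM$. By Poincar\'e duality on $\cB$, this means that $e_\sM\in e_\fg H^*(\cB)$.
\end{proof}

We can now deduce (\ref{goal}) from (b). Let $S$ be a matching. The identity
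\[ (1-\kappa e^{-\theta})+\kappa e^{-\theta}(1-\kappa e^{\theta})=1-q^{-1} \]
shows that $b_S$ is an $R$-linear combination of the elements
\[ b\prod_{\theta\in S'}\frac{1-\kappa e^{\theta}}{1-\kappa e^{-\theta}},\qquad S'\subset S. \]
Each of these has the form $b^\nu$. To find $\nu$, start from $\langle\ep_k,\nu\rangle=r+1-k$. For each $\ep_k-\ep_{k+1}\in S'$, exchange the values at $k$ and $k+1$. If $\ep_{r-1}+\ep_r\in S'$, replace the last two values by $1,-2$. No index occurs twice in $S'$, so $\nu$ remains strictly dominant, and the weights in $\Theta$ which become negative are exactly those in $S'$.

Proposition \ref{euler} therefore gives (\ref{goal}). This proves Theorem \ref{thm} in codimension one.

\section{Bessel models and Arthur parameters}\label{secarthur}

Let $V=W\oplus Fe\oplus L\oplus L^*$, where $L,L^*$ are dual isotropic spaces of dimension $d\ge1$, and take lattices adapted to this decomposition. The Bessel subgroup is $H=\SO(W)\ltimes U$, where $U\subset\SO(V)$ is the unipotent radical of the stabilizer of a full flag in $L$. It carries the generic character $\psi$ defined by $e$. Write $\pi(s)=\pi\otimes\sigma$. We reduce to codimension one as in \cite[\S15]{GGP1}, using a principal series where that paper uses a supercuspidal representation.

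Let $W^\sharp=V\oplus Fe'$ with $(e',e')=-(e,e)$. The stabilizer of the isotropic subspace $L^\sharp=L\oplus F(e+e')$ has Levi subgroup $\GL_{d+1}\times\SO(W)$. Let $\tau=\chi_1\times\dots\times\chi_{d+1}$ be an unramified principal series with very general characters $\chi_l$, and put
\[ \sigma^\sharp=\Ind^{\SO(W^\sharp)}(\tau\otimes\sigma). \]
This representation is irreducible and unramified. Its Satake parameter is that of $\sigma$ together with the $\chi_l(\varpi)^{\pm1}$. These new eigenvalues do not affect (c). By Lemma \ref{linear}, the rest of Theorem \ref{thm} follows from the next lemma.

\begin{lemma}
$\Hom_{\SO(V)}(\sigma^\sharp\otimes\pi,\C)\simeq\Hom_H(\pi\otimes\sigma,\psi)$.
\end{lemma}

\begin{proof}
Call a representation of $\SO(V)$ \emph{negligible} if it is parabolically induced from a representation of a Levi subgroup $\GL_l\times\SO_m$, $l\ge1$, on which the centre of $\GL_l$ acts by a product of $l$ distinct $\chi$'s times a character independent of $\tau$. The Jacquet modules of $\pi^\vee$ have finitely many exponents. By second adjointness and the choice of $\tau$, all Ext groups from a negligible representation to $\pi^\vee$ vanish.

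We filter $\sigma^\sharp$ by the orbits of $\SO(V)$ on the conjugates of $L^\sharp$. Those contained in $V$ form at most two closed orbits, and these contribute negligible representations. The others form one open orbit. Its stabilizer is the semidirect product of $\GL(L)\times\SO(W)$ with the unipotent radical of the stabilizer of $L$. It acts on $L^\sharp$ through the mirabolic subgroup.

The restriction of $\tau$ to the mirabolic subgroup has the Bernstein--Zelevinsky filtration (\cite{BZ}), with pieces induced from the derivatives $\tau^{(k)}$, $1\le k\le d+1$. For $k\le d$, the derivative is a representation of $\GL_{d+1-k}$ glued from products of $d+1-k$ of the $\chi$'s. The corresponding piece of $\sigma^\sharp$ is induced from the parabolic subgroup stabilizing a subspace of $L$ of that dimension, so it is glued from negligible representations.

The last derivative is one-dimensional. It contributes the compact induction of $\sigma\otimes\psi^{-1}$ from $H$ to $\SO(V)$. So $\sigma^\sharp$ and this induced representation have the same maps to $\pi^\vee$, and Frobenius reciprocity finishes the proof.
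\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $|x|=1$ and $a\ge1$, the number $m_i(xq^{\pm(a-1)/2})$ is the multiplicity of $x$ in
\[ \rho_{i,a}\oplus\rho_{i,a+2}\oplus\rho_{i,a+4}\oplus\cdots, \]
and there are no other eigenvalues. So for $|z|\ge1$ the minimum in (\ref{ineq}) is $m_i(q^{1/2}z)$.

The exception in (c) has no effect here. Indeed, $\rho_{0,a}$ is symplectic for even $a$, so $m_0(\pm q^{1/2})$ is even, as is $m_1(\pm1)$. Thus (c) says that all the virtual representations
\[ \Delta_{j,a}=\rho_{j,a}-\rho_{i,a+1}+\rho_{j,a+2}-\rho_{i,a+3}+\cdots \]
are effective.

We have $\rho_{j,a}=\Delta_{j,a}+\Delta_{i,a+1}$. If the $\Delta$'s are effective, then $\rho^-_{j,a}=\Delta_{j,a}$ and $\rho^+_{j,a}=\Delta_{i,a+1}$ show that the pair is relevant. Conversely, for a relevant pair the alternating sum telescopes to $\Delta_{j,a}=\rho_{j,a}^-$.
\end{proof}

\section{A general remark}\label{secgeneral}

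Our result concerns the $K$-spherical member of an unramified $L$-packet, which is the member that \cite{GGP2} predicts to be distinguished. It is the whole packet unless both $1$ and $-1$ are eigenvalues of $s$ on $E_0$. In that case there is a second member, about which we prove nothing. We have also not treated non-split groups, unitary groups or Fourier--Jacobi models.

Much of the argument does not depend on the orthogonal group. Suppose that a model has a unique spherical function for each parameter, given by a formula like (\ref{kms}) in which $b=b^\nu$ for a symplectic representation $\sM$ of the dual group. Formulas of this shape are proved in \cite{S2} for a number of models. Section \ref{seciwahori} then gives $b\in b_0R+J_s$ as a necessary condition for distinction, and Proposition \ref{euler} applies without change. To conclude that (b) is sufficient, one needs generators of the Iwahori invariants whose polynomials lie in the ideal generated by the $b^\nu$.

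Such generators are suggested by the expected description of $\cS(X)^I$ in terms of the variety $\mu^{-1}(\fn)$; see \cite{FGT} and, for $\GL_{2n}/\Sp_{2n}$, \cite{Sh}. We have not used that description. In our case Proposition \ref{vanishing} supplies the generators directly, and it is the step that would have to be redone for another model.

\end{document}
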